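\documentclass[a4paper,12pt]{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=2cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\kk}{\mathbf{k}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\uprod}{\prod_{\cU}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Nrd}{\operatorname{Nrd}}
\newcommand{\Rel}{\operatorname{Rel}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\gr}{\operatorname{gr}}
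\newcommand{\ord}{\operatorname{ord}}
\newcommand{\tr}{\operatorname{tr}}

\numberwithin{equation}{section}

\begin{document}

\title{A L\"uroth theorem for the Weyl skew field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $D$ be the first Weyl skew field over an algebraically closed field of characteristic zero. We prove that every noncommutative division subalgebra of $D$ is isomorphic to $D$. In particular, this holds for the invariants of an arbitrary finite group of automorphisms of $D$. Weyl generators are first found modulo large primes, and a rigidity theorem for maximal orders brings them back to characteristic zero.
\end{abstract}

\section*{Introduction}

Let $k$ be an algebraically closed field of characteristic zero and $D_1(k)$ the skew field of fractions of the Weyl algebra $A_1(k)=k\langle x,y\rangle/(yx-xy-1)$. A noncommutative division subalgebra $E\subset D_1(k)$ is known to have finite index \cite{Bell}. The L\"uroth problem for $D_1(k)$ asks whether $E$ must be isomorphic to $D_1(k)$. Its commutative counterpart is Castelnuovo's theorem that unirational surfaces are rational. The problem is a test of Artin's conjectural birational classification of noncommutative surfaces \cite{Artin}, since subalgebras of finite index are a natural place to look for division rings missing from Artin's list (cf.\ the introduction of \cite{Fryer}).

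Alev and Dumas \cite{AD} proved that the answer is positive for the invariants of a finite group of automorphisms of $A_1(\mathbb{C})$. Bell, Ingalls and Ramkumar \cite{BIR} showed that $E$ cannot be the skew field of differential operators on a curve of positive genus. For the quantum plane, the invariants of particular finite groups were computed in \cite[\S13.6]{SVdB} and \cite{Fryer}. In each of these cases one has an explicit description of $E$ to start from. A general $E$ is not even given as the skew field of fractions of an algebra of polynomial growth.

We solve the problem in general by showing that $E\cong D_1(k)$ always holds (see Theorem \ref{theorem:main}). Thus any two noncommuting elements of $D_1(k)$ generate a Weyl skew field, and the theorem of Alev and Dumas holds for every finite group of automorphisms of $D_1(k)$.

Modulo a large prime $p$, the algebra $E$ becomes a division algebra of degree $p$ over the function field of a surface. Studying Weyl algebras through such centers goes back to Tsuchimoto \cite{Tsuchimoto} and to Belov-Kanel and Kontsevich \cite{BKK}. As in \cite[\S4]{LT}, a degree bound lets us carry a finite extension of centers to an ultraproduct and apply geometry in characteristic zero. The outcome is that $E$ has Weyl generators modulo $p$. These are only determined up to conjugation, and nothing bounds their degrees as $p$ grows. The main work is to choose the right conjugate, which amounts to choosing a maximal order. We construct one that is rigid in a suitable sense (see Theorem \ref{theorem:rigid}), and rigidity then forces the degrees to be bounded. Rigidity is also used to pass from positive characteristic to characteristic zero in the work of Dodd \cite{Dodd}.

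The rigid order is constructed in the last two sections. Section \ref{section:chains} attaches a formal differential module and a trace in the style of Tate \cite{Tate} to a subspace that is almost invariant under the Weyl algebra. It takes place in characteristic zero and is independent of the rest. In Section \ref{section:orders} we choose lattices for which these invariants are extremal, and compare them by elementary modifications like those of Langton \cite{Langton}.

We first fix our conventions for working with all large primes at once.

\section{Ultraproducts}\label{section:ultra}

Let $\cU$ be a non-principal ultrafilter on the set of primes. A statement holds for \emph{almost all} $p$ if it holds on a set in $\cU$. Let $k_p$ be an algebraic closure of $\mathbb{F}_p$ and put
$$
\kk=\uprod k_p .
$$
This is an uncountable algebraically closed field of characteristic zero. More generally, an ultraproduct of separably closed fields of characteristic $p$ is algebraically closed.

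Objects in positive characteristic always come in families indexed by $p$, and statements about them are asserted for almost all $p$. We use the same letter for an element of an ultraproduct and for its components. A quantity is \emph{bounded} if it has a bound independent of $p$. For example, a polynomial of bounded degree over $k_p$ is the same as a polynomial over $\kk$. Two points should be kept in mind.

\begin{enumerate}[(i)]
\item A condition imposed for every $g$ in an infinite set is required for each $g$ separately. The set of primes may depend on $g$.
\item\label{item:diagonal} Suppose that countably many conditions are given, and that any finitely many of them can be met for almost all $p$. Then one family meets all of them: for each $p$, meet the first $n\leq p$ conditions with $n$ as large as possible.
\end{enumerate}

\section{The Weyl skew field}

We write $A=A_1(\kk)$ and $D=D_1(\kk)$, and we let $F_j\subset A$ be the span of the monomials of degree at most $j$. Let $A_p$ and $D_p$ be the corresponding algebras over $k_p$. The inclusion $A\subset\uprod A_p$ extends to $D\subset \uprod D_p$.

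\subsection{Positive characteristic}

Put $X=x^p$ and $Y=y^p$. Then $A_p$ is an Azumaya algebra over $k_p[X,Y]$, and $D_p$ is a division algebra of degree $p$ over $Z_p=k_p(X,Y)$ (see \cite{Revoy}). We will use Jacobson's formula $(y+\phi)^p=y^p+\phi^p+\phi^{(p-1)}$, where $\phi$ is a function of $x$.

\begin{lemma}\label{lemma:charp}
\begin{enumerate}[(i)]
\item\label{item:norm} If an $n\times n$ matrix over $A_p$ has entries of degree at most $d$, then its reduced norm has degree at most $nd$ in $X,Y$. The entries may involve central indeterminates.
\item\label{item:inner} Let $x,y$ be square matrices over a field $F\supset k_p$ with $[y,x]=1$. For matrix valued derivations $\delta,\delta'$ of an algebra containing $x,y$, put
$$
\langle\delta,\delta'\rangle=\tr(\delta x\,\delta'y-\delta'x\,\delta y).
$$
Then $\langle\delta,\delta'\rangle=0$ if $\delta=[\gamma,-]$ for a matrix $\gamma$.
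\item\label{item:form} If $x,y$ have size $p$, then $X=x^p$ and $Y=y^p$ are scalars and $\tr(dx\wedge dy)=-dX\wedge dY$.
\end{enumerate}
\end{lemma}
\begin{proof}
The matrix in \ref{item:norm} acts on $A_p^n$, which is free of rank $np^2$ over the center with a basis of monomials. The determinant of this action is $\Nrd^p$ and has degree at most $np^2d$ in $x,y$. In \ref{item:inner} we have $\langle\delta,\delta'\rangle=\tr(\gamma\,\delta'[x,y])=0$.

In \ref{item:form} the representation is absolutely simple, so it is determined by the scalars $X,Y$. By \ref{item:inner} the form does not depend on the basis. After a separable extension of $F$ we may therefore take the module $F[x]/(x^p-X)$ with $y=d/dx+\eta x^{p-1}$, where $\eta^pX^{p-1}-\eta=Y$. In the monomial basis, $\tr(dx\wedge dy)=dX\wedge d\eta=-dX\wedge dY$.
\end{proof}

\subsection{Division subalgebras}\label{section:sub}

Fix a noncommutative division subalgebra $E\subset D$. Bell's theorem \cite{Bell} concerns the skew field of fractions of an affine domain of Gelfand--Kirillov dimension less than three over an algebraically closed field. It states that such a skew field has finite left dimension over each of its noncommutative division subalgebras. Applying it to $A$ and $A^{\mathrm{op}}$, we see that $D$ has finite dimension over $E$ on both sides.

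Let $b_1=1,b_2,\dots,b_r$ be a right $E$-basis of $D$. Left multiplication gives a homomorphism $\rho:D\to M_r(E)$ with
\begin{equation}\label{eq:rho}
\rho(b_j)e_1=e_j,\qquad \rho(a)e_1=e_1a\quad\text{for } a\in E,
\end{equation}
where $e_1,\dots,e_r$ is the standard basis. We denote the entries of $\rho(x)$ and $\rho(y)$ by $a_i$. By \eqref{eq:rho} they generate $E$ as a division algebra. Let $E_p\subset D_p$ be the division $k_p$-algebra generated by the $a_i$, and let $L_p$ be its center. Then $E\subset\uprod E_p$.

\begin{lemma}\label{lemma:index}
We have $D_p=E_p\otimes_{L_p}Z_p$, and $b_1,\dots,b_r$ is a right $E_p$-basis of $D_p$ in which left multiplication is given by $\rho$. In particular, $[Z_p:L_p]=r$.
\end{lemma}
\begin{proof}
The algebra $E_pZ_p$ is noncommutative and $D_p$ has prime degree. Hence $E_pZ_p=D_p$, which gives the first claim.

The matrices $\rho(x),\rho(y)$ make $E_p^r$ an $(A_p,E_p)$-bimodule. The annihilator in $k_p[X,Y]$ of a composition factor is a prime ideal. If it were nonzero, then $A_p$ would split over its residue field by Tsen's theorem. This would give $p$ nonzero orthogonal idempotents in $M_s(E_p)$ for some $s\leq r<p$, which is impossible. Therefore $\rho$ extends to $D_p\to M_r(E_p)$.

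The identity $\rho(a)e_1=e_1a$ holds for the $a_i$ and hence on $E_p$. Thus $d\mapsto\rho(d)e_1$ is an injective map $D_p\to E_p^r$ of right $E_p$-spaces, and it sends $b_j$ to $e_j$.
\end{proof}

\subsection{The center modulo $p$}

Put $L=\kk(X,Y)\cap\uprod L_p$. By Lemma \ref{lemma:charp}\ref{item:norm}, $\Nrd(a)\in L$ for every $a\in E$.

\begin{lemma}\label{lemma:center}
The field $L$ has finite index in $\kk(X,Y)$, and any finite set of generators of $L$ generates $L_p$. Furthermore, $dX\wedge dY\in\Omega^2_{L/\kk}$.
\end{lemma}
\begin{proof}
Let $\Phi(s,t)$ be the norm of $t-X-sY$ from $Z_p$ to $L_p$. Then
$$
\Phi(s^p,t^p)=\Nrd\bigl(t-\rho(x)-s\rho(y)\bigr).
$$
Clearing denominators and using Lemma \ref{lemma:charp}\ref{item:norm}, we see that the coefficients of $\Phi$ lie in $L$. Let $L'_p\subset L_p$ be the field they generate. Since $r<p$, the root $X+sY$ of $\Phi$ is simple. Differentiating $\Phi(s,X+sY)=0$ with respect to $s$ shows that $X+sY$ generates $Z_p(s)$ over $L'_p(s)$. Hence $[Z_p:L'_p]\leq r$ and $L_p'=L_p$. The first two claims follow.

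Let $\widetilde D_p$ be the localization of the Weyl algebra over $W_2(k_p)$ at the elements that are nonzero modulo $p$. The formula $[\tilde z,\tilde z']=p\{z,z'\}$, for lifts of $z,z'\in Z_p$, defines a Poisson bracket on $Z_p$ with $\{X,Y\}=1$ (see \cite{BKK}). For the last claim it suffices to prove that $L_p$ is closed under this bracket.

As $\kk$ has characteristic zero, it lifts to the square zero extension $\uprod W_2(k_p)$. Thus $D$ lifts to $\uprod\widetilde D_p$. Let $\widetilde E_p$ be the smallest subring of $\widetilde D_p$ that contains $W_2(k_p)$ and the lifted $a_i$ and is closed under inverting units of $\widetilde D_p$. The lifts of $\rho(x),\rho(y)$ define $\tilde\rho:\widetilde D_p\to M_r(\widetilde E_p)$, since invertibility can be tested in $M_r(E_p)$. As before, $\tilde\rho(a)e_1=e_1a$ on $\widetilde E_p$. So if $pd\in\widetilde E_p$, then $pd=p\tilde\rho(d)_{11}\in p\widetilde E_p$. Lifting $z,z'\in L_p$ to $\widetilde E_p$, we get $\{z,z'\}\in E_p\cap Z_p=L_p$.
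\end{proof}

Next we need the Poisson version of the L\"uroth problem, which is raised in the introduction of \cite{GZ}. We use the following theorem of Miyanishi--Sugie, Fujita and Russell (see \cite{Russell}, \cite[Chapter 2]{Miyanishi}). Let $Q$ be a connected simple normal crossing divisor on a smooth projective rational surface $S$, with $|n(K_S+Q)|=\emptyset$ for all $n>0$. Then $S\setminus Q$ contains an open subset of the form $C\times\mathbb{A}^1$.

\begin{proposition}\label{proposition:poisson}
There exist $U,V$ with $L=\kk(U,V)$ and $dU\wedge dV=dX\wedge dY$.
\end{proposition}
\begin{proof}
Let $\omega=dX\wedge dY$. For a divisorial valuation $\nu$ put $a(\nu)=1+\ord_\nu\omega$. Under a finite extension, $a$ is multiplied by the ramification index. The curves of $\PP^2$ have $a=1$, except for the line at infinity, which has $a=-2$.

By Castelnuovo's theorem $L$ is rational. Resolving the rational map from a model of $L$ to a symmetric power of $\PP^2$, we find a smooth projective model $S$ whose normalization $S'$ in $\kk(X,Y)$ maps to $\PP^2$ by a morphism. Write $\operatorname{div}\omega=Z-Q$ on $S$, where $Z,Q$ are effective without common components. The curves of $S'$ above $Z$ have $a\geq2$, so they are contracted in $\PP^2$. Hence the components of $Z$ have negative definite intersection matrix.

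If $Z\neq0$, then $K_S\cdot Z\leq Z^2<0$, so $Z$ contains a $(-1)$-curve. Contracting it preserves negative definiteness. We may therefore assume that $Z=0$. This remains true after blowing up points of $Q$.

Some valuation of $L$ has $a<0$, and its center must lie on $Q$. After blowing up points of $Q$, we may thus assume that $Q$ is not reduced and that its support has simple normal crossings. Then $K_S+Q_{\mathrm{red}}\sim-(Q-Q_{\mathrm{red}})$ has no effective multiple. Also $Q$ is connected, since $H^1(S,K_S)=0$. So $S\setminus Q$ contains a cylinder $C\times\mathbb{A}^1$ with $\kk(C)=\kk(U)$. Let $V'$ be the coordinate on $\mathbb{A}^1$. As $\omega$ has no zeros or poles on the cylinder, $\omega=h(U)\,dU\wedge dV'$. Take $V=h(U)V'$.
\end{proof}

\begin{corollary}\label{corollary:modp}
For any $U,V$ as in Proposition \ref{proposition:poisson}, $E_p$ is generated by elements $u,v$ with $[v,u]=1$, $u^p=U$ and $v^p=V$.
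\end{corollary}
\begin{proof}
For a field $F\supset k_p$ there is an additive map $\Omega^1_F\to\operatorname{Br}(F)$ that sends $f\,dg/g$ to the cyclic algebra $[f,g)$ and kills exact forms \cite[\S9.2]{GS}. It also kills $c\,dg/g$ for $c\in k_p$. Since $(xy)^p-xy=XY$, it sends $Y\,dX$ to the class of $D_p$, up to a universal sign.

The form $Y\,dX-V\,dU$ is closed on $\kk(X,Y)$, so it equals $dh+\sum c_i\,dg_i/g_i$ with $c_i\in\kk$. Hence $E_p$ and the Weyl skew field with center $k_p(U,V)=L_p$ have the same Brauer class over $Z_p$. As $[Z_p:L_p]$ is prime to $p$, they are isomorphic over $L_p$.
\end{proof}

\subsection{Orders}

Let $\cA\subset E_p$ be a maximal order over $k_p(U)[V]$. The ring $k_p(u)[v]$ is such an order, and it is a principal ideal domain. Hence $\cA$ is conjugate to it. For a matrix $g$ over $E$ with $n$ columns, put
$$
\Rel(g)=\{z\in\cA^n\mid gz=0\}.
$$
This is a direct summand of the right module $\cA^n$. We call a $k_p$-linear derivation $\delta$ from $\cA$ to a bimodule $B$ \emph{tangent} if
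$$
\delta(\Rel(g))\subset\Rel(g)B\qquad\text{for every matrix $g$ over $E$.}
$$
The same terminology will be used for localizations of $\cA$. Tangency passes to quotients of $B$ and to sub-bimodules containing $\delta(\cA)$.

\begin{definition}\label{definition:rigid}
The order $\cA$ is \emph{rigid} if the following conditions hold.
\begin{enumerate}[(i)]
\item\label{item:bounded} The numbers $\frac1p\dim_{k_p(U)}(\cA+a_i\cA)/\cA$ are bounded.
\item\label{item:rigid} Let $B$ be an $\cA$-bimodule that is central and finite dimensional over $k_p(U)$, and on which the eigenvalues of $b\mapsto Vb-bV$ are separable over $k_p(U)$. Then every tangent derivation $\cA\to B$ is zero.
\end{enumerate}
\end{definition}

\section{The main result}

Theorem \ref{theorem:rigid} below says that a rigid order exists for a suitable choice of $U,V$. Fix one, and conjugate $u,v$ so that $\cA=k_p(u)[v]$. Put
$$
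K=\uprod k_p(u).
$$
This is a differential field under $d/du$. The subfield $\kk(u)$ is algebraically closed in $K$, because a rational root of a polynomial over $k_p[u]$ of bounded degree has bounded degree. The ring $K[v]$ of differential operators and its skew field of fractions $K(v)$ lie in $\uprod E_p$. Elements of $E_p$ and of $K(v)$ have expansions in $v^{-1}$, and therefore an order and a leading coefficient.

\begin{lemma}\label{lemma:order}
We have $E\subset K(v)$, and the leading coefficients of elements of $E$ lie in $\kk(u)$.
\end{lemma}
\begin{proof}
Let $a\in E$ have leading term $\alpha v^n$ in $E_p$. By Wedderburn's factorization theorem, $\Nrd(a)$ is a product of $p$ conjugates of $a$. So its leading term is $\alpha^pV^n$. Since $\Nrd(a)\in\kk(U,V)$, the integer $n$ is bounded and $\alpha\in\kk(u)$.

Let $Q_i$ generate the right ideal $\{z\in\cA\mid a_iz\in\cA\}$. Then $(\cA+a_i\cA)/\cA\cong\cA/Q_i\cA$ has dimension $p\ord Q_i$ over $k_p(U)$. Thus $Q_i$ and $a_iQ_i$ have bounded order.
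\end{proof}

It remains to bound the degrees in $u$. This is where Definition \ref{definition:rigid}\ref{item:rigid} enters.

\begin{lemma}\label{lemma:main}
After replacing $v$ by $v+h$ for some $h\in K$, we have $E=\kk(u)(v)$.
\end{lemma}
\begin{proof}
Since $E$ is noncommutative, it contains an element $b$ of order $n\neq0$. It also contains an element $a$ of order zero with nonconstant leading coefficient. Otherwise all elements of $E$ would be Laurent series over $\kk$ in a single element. Choose $h$ so that the coefficient of $v^{n-1}$ in $b$ vanishes. This does not change $\cA$, and $v^p-V\in k_p(U)$.

Write $a_i=P_iQ_i^{-1}$, where $P_i,Q_i\in K[v]$ have no common right factor and $Q_i$ is monic. Let $K_0\subset K$ be the differential field generated over $\kk(u)$ by their coefficients. We claim that $K_0=\kk(u)$.

Suppose not. Then $K\otimes_{K_0}\Omega^1_{K_0/\kk(u)}$ is a nonzero finitely generated module over $K[\nabla]$, where $\nabla(d\phi)=d(\phi')$. Let $T$ be a simple quotient. It is finite dimensional over $K$, so it is an ultraproduct of differential modules $T_p$ over $k_p(u)$ of bounded dimension. Consider the $K[v]$-bimodule $T[v]$, where $v\eta-\eta v=\nabla\eta$ for $\eta\in T$. Applying $d$ to coefficients gives a derivation $\delta:K_0[v]\to T[v]$. It extends to a derivation from $K_0(v)$ to the $K(v)$-bimodule $T(v)=T[v]\otimes_{K[v]}K(v)$. We define $T_p[v]$ and $T_p(v)$ in the same way.

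We first reduce $\delta|_E$ modulo $p$. The matrices $\rho(x)+\eps\delta\rho(x)$ and $\rho(y)+\eps\delta\rho(y)$ satisfy the Weyl relation over the square zero extension $E_p\oplus\eps T_p(v)$. They define a homomorphism $\rho^\eps$ on $D_p$ that lifts $\rho$. By \eqref{eq:rho}, $\rho^\eps(a_i)e_1=e_1(a_i+\eps\delta a_i)$. So there is a derivation $\delta_p:E_p\to T_p(v)$ with $\rho^\eps(z)e_1=e_1(z+\eps\delta_pz)$ for $z\in E_p$, and it agrees with $\delta$ on $E$.

Let $g$ be a matrix over $E$. Its kernel over $K_0[v]$ is a direct summand, and a basis of this kernel is also a basis of $\Rel(g)$. For a vector $z$ in this basis,
$$
g\,\delta_p(z)=-\delta(g)z=g\,\delta(z).
$$
Thus $\delta_p(z)-\delta(z)\in\Rel(g)T_p(v)$, while $\delta(z)$ has entries in $T_p[v]$. It follows that the derivation
$$
\cA\longrightarrow T_p(v)/T_p[v]
$$
induced by $\delta_p$ is tangent. Its image lies in the sub-bimodule generated by the images of $u$ and $v$, which is finite dimensional over $k_p(U)$. The commutator with $V$ acts through the $p$-curvature $\nabla^p$ of $T_p$. The characteristic polynomial of $\nabla^p$ has coefficients in $k_p(U)$ and degree less than $p$. By rigidity, $\delta_p(\cA)\subset T_p[v]$.

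Assume that $\delta_p\neq0$, and put $s=\max(\ord\delta_pu,\ \ord\delta_pv-1)$. Then $s\geq-1$, and $\delta_p$ raises orders by at most $s$. It induces a nonzero derivation
$$
\sigma:k_p(u)[\xi^{\pm1}]\longrightarrow T_p[\xi^{\pm1}]
$$
of degree $s$ on leading terms. The leading coefficients of $a$ and $b$ lie in $\kk(u)$, so $\ord\delta a\leq-1$ and $\ord\delta b\leq n-2$. If $s\geq0$, then $\sigma$ kills the leading term of $a$ and hence kills $u$. If $s=-1$, then $\delta_pu=0$. In both cases $\sigma$ kills $u$ and the leading term of $b$. Hence $\sigma=0$, a contradiction.

So $\delta$ vanishes on $E$, and $\delta P_i=a_i\,\delta Q_i$. Choose $R_i,R_i'\in K[v]$ with $R_iP_i+R_i'Q_i=1$. Then
$$
Q_i^{-1}\delta Q_i=R_i\,\delta P_i+R_i'\,\delta Q_i\in T[v].
$$
The left side has negative order, as $Q_i$ is monic. Thus $\delta Q_i=\delta P_i=0$. But their coefficients generate $T$ over $K[\nabla]$, so $T=0$. This proves the claim.

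Now $E$ is a noncommutative division subalgebra of the Weyl skew field $\kk(u)(v)$, and its reduction $E_p$ is all of $k_p(u)(v)$. By Lemma \ref{lemma:index}, applied to this inclusion, the index is one.
\end{proof}

\begin{theorem}\label{theorem:main}
Let $k$ be an algebraically closed field of characteristic zero. Every noncommutative division $k$-subalgebra $E$ of $D_1(k)$ is isomorphic to $D_1(k)$.
\end{theorem}
\begin{proof}
For $k=\kk$ this follows from Theorem \ref{theorem:rigid} and Lemma \ref{lemma:main}. In general, $E$ is generated by finitely many elements $a_i$, as in Section \ref{section:sub}. They lie in $D_1(k_0)$ for a countable algebraically closed subfield $k_0\subset k$, which we embed in $\kk$. Over $\kk$ there are then rational expressions $u,v$ in the $a_i$ such that $[v,u]=1$ and the $a_i$ are rational expressions in $u,v$.

Write all intermediate results as fractions. These identities then amount to finitely many equations in $A_1(R)$ and the nonvanishing of finitely many denominators, for a finitely generated $k_0$-algebra $R\subset\kk$. A suitable homomorphism $R\to k_0$ preserves all of them. So $E$ is generated by a pair with $[v,u]=1$, and the theorem follows because $A_1(k)$ is simple.
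\end{proof}

\begin{corollary}
If $G$ is a finite group of $k$-algebra automorphisms of $D_1(k)$, then $D_1(k)^G\cong D_1(k)$.
\end{corollary}
\begin{proof}
The skew field $D_1(k)$ has finite dimension over $D_1(k)^G$ and satisfies no polynomial identity. Hence $D_1(k)^G$ is noncommutative.
\end{proof}

The rest of the paper is devoted to Theorem \ref{theorem:rigid}.

\section{Almost invariant subspaces}\label{section:chains}

In this section $\kappa$ is an algebraically closed field containing $\kk$, and dimensions are taken over $\kappa$.

\subsection{Differential modules}

Put $t=x^{-1}$. A \emph{differential module} is a finite dimensional $\kappa((t))$-space with an operator $y$ satisfying $[y,\phi]=d\phi/dx$. Let $J_s$ denote the indecomposable unipotent module of rank $s$. We recall two standard facts.

\begin{enumerate}[(D1)]
\item\label{item:LT} (Levelt--Turrittin, see \cite[Chapter 3]{vdPS}.) Every differential module is a direct sum of modules $H\otimes J_s$ with $H$ simple. The space $\Hom(H\otimes J_s,H'\otimes J_{s'})$ has dimension $\min(s,s')$ if $H\cong H'$, and is zero otherwise. Simple modules over $\kk((t))$ stay simple over $\kappa((t))$. In particular, a module is defined over $\kk$ if and only if its composition factors are.
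\item\label{item:index} (See \cite{Malgrange}.) A basis of a module $P$ of rank $n$ identifies $\Hom(P,H)$ with the kernel of an operator $f=y-\Theta$ on $H^n$, where $\Theta$ is a matrix of Laurent series. For a $\kappa[[t]]$-lattice $H_0\subset H$, the space $fH_0^n$ lies between two lattices. The index
$$
i_f(H)=[fH_0^n:H_0^n]+\dim(\ker f\cap H_0^n)
$$
is independent of $H_0$ and additive in exact sequences. Here $[-:-]$ denotes relative dimension.
\end{enumerate}

\subsection{Good chains}

Consider a chain $\Lambda_0\subset\Lambda_1\subset\cdots$ of subspaces of an $A\otimes_\kk\kappa$-module with $F_1\Lambda_j\subset\Lambda_{j+1}$. We call it \emph{good} if
$$
\gr\Lambda=\bigoplus_{j\geq1}\Lambda_j/\Lambda_{j-1}
$$
is a finitely generated $\kappa[x]$-module. Let $m$ be its rank. For $j\geq l\gg0$ the map $x:\Lambda_j/\Lambda_l\to\Lambda_{j+1}/\Lambda_{l+1}$ is then bijective. For arbitrary integers $j\geq l$ we can therefore form the spaces
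$$
x^{-s}(\Lambda_{j+s}/\Lambda_{l+s}),\qquad s\gg0,
$$
with $y\,x^{-s}w=x^{-s-1}(xy-s)w$. Let $H_j$ be their inverse limit as $l\to-\infty$, and put $H=\bigcup_jH_j$. Then $H$ is a differential module of rank $m$, the subspace $H_0$ is a lattice in it, and $H_j=x^jH_0$. Moreover, $H_j/H_l=\Lambda_j/\Lambda_l$ for $j\geq l\gg0$, compatibly with $x$ and $y$.

A subspace $\Lambda$ is \emph{good} if the chain $\Lambda_j=F_j\Lambda$ is good. Then
$$
\dim\Lambda_j/\Lambda=mj+\chi\qquad\text{for } j\gg0,
$$
and we call $(m,\chi)$ the \emph{type} of $\Lambda$. Here $\gr\Lambda$ is generated in degree one over $\kappa[x,y]$. So the images of its graded pieces in $H_0/H_{-1}$ grow strictly until they fill this space. Hence $\chi\geq-m^2$, and the types are well ordered lexicographically.

Let $\Lambda_j\subset\Lambda'_j$ be two chains, not necessarily good. Put $G_j=\Lambda_j'/\Lambda_j$, with the three maps $G_j\to G_{j+1}$ induced by $1,x,y$. For $j\geq l$ the snake lemma gives
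\begin{equation}\label{eq:snake}
0\to\ker(G_l\to G_j)\to\Lambda_j/\Lambda_l\to\Lambda'_j/\Lambda'_l\to\coker(G_l\to G_j)\to0.
\end{equation}

\begin{lemma}\label{lemma:chains}
\begin{enumerate}[(i)]
\item\label{item:class} If both chains are good, then the class $[H']-[H]$ in the Grothendieck group of differential modules depends only on the system $(G_j)$.
\item\label{item:sub} If $(\Lambda'_j)$ is a good chain, then $\Lambda=\Lambda'_0$ is a good subspace and $H$ embeds in $H'$.
\end{enumerate}
\end{lemma}
\begin{proof}
The terms of \eqref{eq:snake} are finite dimensional, so the sequence stays exact in the limit. This proves \ref{item:class}.

For \ref{item:sub}, take $\Lambda_j=F_j\Lambda$. View $G=\bigoplus G_j$ as a graded $\kappa[x,z]$-module, where $z$ is induced by $1$. Since $G/zG$ is a quotient of $\gr\Lambda'$, the module $G$ is finitely generated. Its $z$-torsion is therefore killed by a fixed power of $z$ and finitely generated over $\kappa[x]$. By \eqref{eq:snake} with $l=j-1$, the subspace $\Lambda$ is good. The left hand terms of \eqref{eq:snake} have inverse limit zero, so $H\to H'$ is injective.
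\end{proof}

Call an $n\times N$ matrix $h$ over $A$ a \emph{test matrix} if it has the form $(1\mid g)$, with an identity block of size $n$. Put
$$
\ell_h(\Lambda)=\dim h\Lambda^N/\Lambda^n .
$$
For instance, $F_j\Lambda=h\Lambda^N$ for a test matrix with one row.

\begin{lemma}\label{lemma:semicont}
Let $\Lambda,\Lambda'$ be good subspaces of the same type with $[H]=[H']$. Suppose that $\ell_h(\Lambda')\leq\ell_h(\Lambda)$ for every test matrix $h$. If $f=y-\Theta$ with $\Theta\in M_n(\kk((t)))$, then
$$
\dim\bigl(\ker f\cap (H'_0)^n\bigr)\geq\dim\bigl(\ker f\cap H_0^n\bigr).
$$
\end{lemma}
\begin{proof}
Fix $l\ll0$. By \ref{item:index},
$$
\dim(fH_0^n+H_l^n)/H_l^n=i_f(H)-lmn-\dim(\ker f\cap H_0^n).
$$
On the left side we may replace $\Theta$ by a Laurent polynomial. For $s\gg s'\gg0$ the operator $f_1=x^sfx^{-s'}$ then lies in $M_n(A)$, and the left side equals
$$
\dim(f_1\Lambda_{s'}^n+\Lambda_{l+s}^n)/\Lambda_{l+s}^n=\ell_h(\Lambda)-n\bigl(m(l+s)+\chi\bigr)
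$$
for a test matrix $h$. The same formulas hold for $\Lambda'$ with the same $h$, and $i_f(H')=i_f(H)$.
\end{proof}

\subsection{A trace}

Let $R$ be $\kappa$ or the dual numbers $\kappa[\eps]$. Let $\Lambda$ be a free $R$-submodule of an $A\otimes_\kk R$-module, with $F_1\Lambda/\Lambda$ finite dimensional. Since $R$ is self-injective, there is an $R$-linear projection $\Pi$ onto $\Lambda$. Following \cite{Tate}, put
$$
\tau(\Lambda)=\tr_R\bigl([\Pi y,\Pi x]-1\mid\Lambda\bigr)\in R .
$$
The operator has finite rank. Its trace is unchanged if $\Pi x$ and $\Pi y$ are modified by operators of finite rank. In particular, $\tau(\Lambda)$ does not depend on $\Pi$. If $\Lambda'\subset\Lambda$ is free of finite corank, we may extend operators on $\Lambda'$ by zero on a complement. This gives
\begin{equation}\label{eq:shift}
\tau(\Lambda')=\tau(\Lambda)+\operatorname{rank}_R\Lambda/\Lambda' .
\end{equation}
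The definition and \eqref{eq:shift} make sense over a field of any characteristic.

\begin{lemma}\label{lemma:tau}
\begin{enumerate}[(i)]
\item\label{item:local} Let $\Lambda$ be good of type $(m,\chi)$, with all $\Lambda_j$ free over $R$. Then $\tau(\Lambda)=\tau(H_0)+\chi/\dim R$.
\item\label{item:residue} In any characteristic, if $x,y\in M_n(R((\pi)))$ and $\Lambda=R[[\pi]]^n$, then $\tau(\Lambda)=\Res\tr(y\,\partial_\pi x)\,d\pi$.
\end{enumerate}
\end{lemma}
\begin{proof}
Compute $\tau(\Lambda_j)$ with the operators that equal $x,y$ on $\Lambda_{j-1}$ and vanish on a complement. Their commutator is the identity on $\Lambda_{j-2}$. So $\tau(\Lambda_j)$ depends only on the filtered module $\Lambda_j/\Lambda_{j-4}$ and the maps $x,y:\Lambda_{j-1}/\Lambda_{j-4}\to\Lambda_j/\Lambda_{j-3}$. Hence $\tau(\Lambda_j)=\tau(H_j)$ for $j\gg0$, and \ref{item:local} follows from \eqref{eq:shift}.

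In \ref{item:residue}, write $x=\sum x_i\pi^i$ and $y=\sum y_i\pi^i$, and let $\Pi$ drop the negative powers of $\pi$. Then
$$
\tau(\Lambda)=\tr\bigl(\Pi x(1-\Pi)y-\Pi y(1-\Pi)x\bigr)=\sum_i i\tr(x_iy_{-i}).\qedhere
$$
\end{proof}

\section{Rigid orders}\label{section:orders}

We return to $E\subset D$, with $U,V$ as in Proposition \ref{proposition:poisson}.

\subsection{Lattices along a curve}

Let $C$ be an irreducible curve in the $(U,V)$-plane over $k_p$, with equation $\pi$. Let $\cO$ be the completed strict henselization of the local ring of $C$. Choose a linear form $w$ in $U,V$ with $dw\neq0$ on $C$. Then $\cO=\kappa_p[[\pi]]$, where $\kappa_p$ is a separable closure of $k_p(w)$, and $dU\wedge dV$ is a unit times $dw\wedge d\pi$. By Corollary \ref{corollary:modp}, $E_p$ contains an Azumaya algebra over $k_p[U,V]$. Hence
$$
E_p\otimes_{L_p}\kappa_p((\pi))=\End(S)
$$
for a $\kappa_p((\pi))$-space $S$ of dimension $p$.

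We let $x,y$ act on $S^r$ through $\rho$. Over a separable extension, $S^r$ is a direct sum of modules of dimension $p$, one for each embedding of $Z_p$ over $L_p$. So Lemma \ref{lemma:charp}\ref{item:form} gives
\begin{equation}\label{eq:form}
\tr(dx\wedge dy)=-r\,dU\wedge dV\qquad\text{on } S^r .
\end{equation}

Put $\kappa=\uprod\kappa_p$. An $\cO$-lattice $\cL\subset S$ gives a subspace $\Lambda=\uprod\cL^r$ of the $A\otimes_\kk\kappa$-module $\uprod S^r$. We call $\cL$ \emph{tame} if $\Lambda$ is good and the composition factors of $H$ are defined over $\kk$. This does not depend on $w$. Indeed, $\pi$ acts nilpotently on $\gr\Lambda$ and on $H$, and on the quotients of the $\pi$-adic filtrations the coefficient field acts through the residue field.

Choose $0\neq q\in\kk[X,Y]$ with $U,V\in\kk[X,Y,q^{-1}]$ and $a_i\in A_p[q^{-1}]$. This is possible by Lemma \ref{lemma:charp}\ref{item:norm}. Then choose $0\neq\Delta\in\kk[U,V]$ such that $X,Y,q^{-1}$ are integral over $\kk[U,V,\Delta^{-1}]$. We call the finitely many components of $\Delta=0$ \emph{exceptional}, and all other curves \emph{ordinary}.

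The $a_i$ generate an order $\cA^\circ\subset E_p$ over $k_p[U,V,\Delta^{-1}]$. If $C$ is ordinary, then $\cA^\circ$ preserves a lattice $\cL$, which is tame of type $(0,0)$ with $\tau=0$. A subspace of $\cL/\pi\cL$ stable under the $a_i$ has dimension divisible by $p$, as one sees by taking the trace of $[y,x]=1$. The same holds after any field extension. By Burnside's theorem and Nakayama's lemma,
\begin{equation}\label{eq:ordinary}
\cA^\circ\otimes\cO=\End(\cL).
\end{equation}

For the exceptional curves we use a variant of Bavula's observation \cite{Bavula} that endomorphisms of Weyl algebras give holonomic bimodules.

\begin{lemma}\label{lemma:tame}
After replacing $x$ by $x+\lambda y$ for a suitable $\lambda\in\kk$, every exceptional curve has a tame lattice.
\end{lemma}
\begin{proof}
Fix an exceptional curve $C$. We first enlarge $D$ so that a Weyl algebra becomes integral along $C$. Extend the valuation of $C$ to $\kk(X,Y)$, and embed this valued field in a field of Laurent series over the algebraic closure of $\kk(C)$. The form $dX\wedge dY$ is regular there.

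If $X$ is integral with nonconstant residue, choose the coefficient field to contain $X$. Regularity then forces $Y$ to be integral, and we put $X'=X$, $Y'=Y$ and $A'=A$.

Otherwise $X=c+X'^n$, where $c\in\kk$, $n\neq0$ and $X'$ is a uniformizer. Regularity of $dX'\wedge d(nX'^{\,n-1}Y)$ gives
$$
nX'^{\,n-1}Y=Y'+\sum_{i<0}c_iX'^{\,i}
$$
with $c_i\in\kk$ and $Y'$ integral. Embed $D$ in the skew field $D'$ of a Weyl algebra $A'=\kk\langle x',y'\rangle$ by
$$
x=\tilde c+x'^n,\qquad nx'^{\,n-1}y=y'+\sum_{i<0}\tilde c_ix'^{\,i}.
$$
Here we choose, componentwise, $\tilde c^{\,p}=c$, $\tilde c_{-1}^{\,p}-\tilde c_{-1}=c_{-1}$ and $\tilde c_i^{\,p}=c_i$ for $i<-1$. By Jacobson's formula and the $p$-linearity of the $p$-curvature, the induced map of centers is the one above, with $X'=x'^p$ and $Y'=y'^p$.

In both cases $X',Y'$ are integral elements of an extension of $\kappa_p((\pi))$ of bounded degree. Over this extension $S$ becomes a $D'_p$-module, and $A'_p$ preserves an $\cO$-lattice $\cL_1$ in it. Put $N=\uprod\cL_1$. For $0\neq a\in A'$ the space $N/aN$ is finite dimensional over $\kappa$, since $\Nrd(a)$ has bounded valuation. We claim that $N^r$ is good, with differential module defined over $\kk$.

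Consider the right $A'$-modules $M_j=\rho(F_j)A'^r\subset D'^r$. Their union $M$ is a finitely generated $(A,A')$-bimodule of finite rank on each side. Hence a component of its characteristic variety in $\mathbb{A}^2\times\mathbb{A}^2$ is generically finite over any factor that it dominates. Every component therefore has dimension at most two, so $\operatorname{GKdim}M\leq2$.

The same bound holds for the $\kk[x,y]\otimes A'^{\,\mathrm{op}}$-module $\gr M=\bigoplus_{j\geq1}M_j/M_{j-1}$. By Bernstein's inequality over the field $\kk(x,y)$, this module is killed by a nonzero form in $x,y$. For all but finitely many $\lambda$, the substitution in the statement makes this form monic in $y$. Then $\gr M$ is finitely generated over $\kk[x]\otimes A'^{\,\mathrm{op}}$. The modules $M_j/M_l$ have finite length, and $F_jN^r/F_lN^r$ is a quotient of $(M_j/M_l)\otimes_{A'}N$. So $N^r$ is good.

Only finitely many simple $A'$-modules occur in the $M_j/M_l$. The modules of finite length with these composition factors have finite dimensional $\Hom$ and $\operatorname{Ext}^1$. By \cite[Chapter IV]{Gabriel}, they form the category of finite dimensional discrete modules over an inverse limit of finite dimensional $\kk$-algebras $R_1\twoheadleftarrow R_2\twoheadleftarrow\cdots$. Let $\Phi$ be the underlying vector space functor on this category, and put $\Psi=-\otimes_{A'}N$. An element of $\varprojlim\Psi(R_i)$ defines a natural transformation $\Phi\to\Psi$. As $\Psi$ is right exact, the images of these transformations span $\Psi$.

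Since $\Phi$ is exact, the spaces $\Phi(M_j/M_l)$ define a differential module over $\kk((t))$ by the construction in Section \ref{section:chains}. The natural transformations map it to the differential module of $N^r$, and their images span the latter by Nakayama's lemma. This proves the claim.

Finally put $\cL=S\cap\cL_1$. The chain $F_jN^r\cap\uprod S^r$ is good, and its differential module embeds in that of $N^r$. By Lemma \ref{lemma:chains}\ref{item:sub}, $\cL$ is tame.
\end{proof}

\subsection{Optimal lattices}

For each exceptional curve choose a tame lattice of smallest type. Let $\Sigma$ be the finite set of composition factors of their differential modules, and let $m_0$ bound their ranks. Put
$$
P=\bigoplus_{H\in\Sigma}H\otimes J_{m_0},
$$
and let $f$ be the operator attached by \ref{item:index} to a basis of $P$ over $\kk((t))$, say of size $n$. Suppose that $H$ has rank at most $m_0$ and composition factors in $\Sigma$. By \ref{item:LT}, the dimension of $\ker f\subset H^n$ is the length of $H$, and the coordinates of $\ker f$ generate a $\kappa[[t]]$-lattice $H^\natural\subset H$. Multiplying the basis of $P$ by a power of $t$, we arrange that $H^\natural\subset H_0$ for each of the chosen lattices.

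Call a tame lattice along any curve \emph{admissible} if its type is smallest for that curve, its composition factors lie in $\Sigma$, and $H^\natural\subset H_0$. By \eqref{eq:shift} and Lemma \ref{lemma:tau}\ref{item:local}, an admissible lattice has
$$
\tau(\Lambda)=\tau(H^\natural)+\chi-\dim H_0/H^\natural .
$$
There are only finitely many possibilities for $H$, and $\tau(H^\natural)\in\kk$. Fix a total order on the additive group of $\kk$ with $1>0$. Then $\tau$ attains a maximum on the admissible lattices along each curve. We call the lattices attaining it \emph{optimal}. Along an ordinary curve these are the lattices stable under $\cA^\circ$.

For a matrix $g$ over $E$ with $N$ columns, let $\Rel(g,\cL)$ be the image of $\ker g\cap\cL^N$ in $(\cL/\pi\cL)^N$. Let $\cL_1,\cL_2$ be lattices along two curves, with an identification of the fields $\kappa_p$ over $k_p$. We write $\pi$ for either equation. A linear map
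$$
\gamma:\cL_1/\pi\cL_1\longrightarrow\cL_2/\pi\cL_2
$$
is \emph{compatible} if it sends $\Rel(g,\cL_1)$ into $\Rel(g,\cL_2)$ for every $g$. The following version of Schur's lemma is the reason for our choices.

\begin{proposition}\label{proposition:schur}
If $\cL_1$ and $\cL_2$ are optimal, then every nonzero compatible map $\gamma$ is bijective. A compatible endomorphism of $\cL_1/\pi\cL_1$ is a scalar.
\end{proposition}
\begin{proof}
Let $s$ be the rank of $\gamma$. Let $\cL'_1\subset\cL_1$ be the preimage of its kernel and $\cL'_2\subset\cL_2$ the preimage of its image. Write $\Lambda^1,\Lambda^2,\Lambda'^1,\Lambda'^2$ for the corresponding subspaces, and $H^1,H^2,H'^1,H'^2$ for their differential modules once these are known to exist. We will show that $\cL_1'$ and $\cL_2'$ are admissible.

Let $h$ be an $n'\times N$ test matrix. By compatibility with $\rho(h)$, the map $\gamma$ induces
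$$
\gamma_h:h\cL_1^{rN}/\pi h\cL_1^{rN}\longrightarrow h\cL_2^{rN}/\pi h\cL_2^{rN},
$$
say of rank $s_h$. The lattice $h(\cL_1')^{rN}$ lies in the preimage of the kernel of $\gamma_h$, and $h(\cL_2')^{rN}$ equals the preimage of its image. Counting lengths for each $p$ gives
$$
\ell_h(\Lambda'^1)\leq\ell_h(\Lambda^1)-s_h+n'rs,\qquad
\ell_h(\Lambda'^2)=\ell_h(\Lambda^2)+s_h-n'rs .
$$
Therefore
\begin{equation}\label{eq:ineq}
\ell_h(\Lambda'^1\oplus\Lambda'^2)\leq\ell_h(\Lambda^1\oplus\Lambda^2).
\end{equation}

Now take for $h$ a row whose entries span $F_j$. Let $G_j$ be the image of $\gamma_h$, and let $\Lambda''_j$ be the kernel of $F_j\Lambda^1\to G_j$. We obtain two inclusions of chains
$$
\Lambda''_j\subset F_j\Lambda^1,\qquad \pi F_j\Lambda^2\subset F_j\Lambda'^2,
$$
with the same quotient system $(G_j)$. Apply \eqref{eq:snake} with $l=j-1$ to both. The kernels embed in $\gr\Lambda^2$, and the cokernels are quotients of $\gr\Lambda^1$. Hence all four chains are good. By Lemma \ref{lemma:chains}, $\Lambda'^1=\Lambda_0''$ is good, $H'^1\subset H''$, and
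$$
[H'']+[H'^2]=[H^1]+[H^2].
$$
Thus $\cL_1'$ and $\cL_2'$ are tame, with composition factors in $\Sigma$.

By \eqref{eq:ineq}, the sum of their types is at most the sum of the types of $\cL_1$ and $\cL_2$. So both have smallest type. Comparing ranks gives $H'^1=H''$. Now Lemma \ref{lemma:semicont} applies to \eqref{eq:ineq}. The kernel of $f$ has the same dimension for $H^1\oplus H^2$ and $H'^1\oplus H'^2$, and for the former it lies in the lattice. Hence it also does so for the latter. This proves that $\cL_1'$ and $\cL_2'$ are admissible.

View $s$ as an element of $\uprod\mathbb{F}_p\subset\kk$. Applying \eqref{eq:shift} for each $p$, we get
$$
\tau(\Lambda'^1)=\tau(\Lambda^1)+rs,\qquad\tau(\Lambda'^2)=\tau(\Lambda^2)-rs .
$$
By optimality $rs=0$ in $\kk$. Thus $p$ divides $s$, and $\gamma$ is bijective.

If $\gamma$ is an endomorphism, then all polynomials in $\gamma$ are compatible. So $\kappa_p[\gamma]$ is a field, of degree $1$ or $p$ over $\kappa_p$. Suppose that the degree is $p$. This field acts on $F_1\cL_1^r/(\cL_1^r+\pi F_1\cL_1^r)$, which has bounded dimension and must therefore vanish. Then the $a_i$ preserve $\cL_1$, and they commute with $\gamma$ by compatibility with their graphs. We get matrices of size $r<p$ over $\kappa_p[\gamma]$ with $[y,x]=1$, which is impossible.
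\end{proof}

\begin{corollary}\label{corollary:descent}
Along each curve $C$ the optimal lattice $\cL$ is unique up to a power of $\pi$. There is an Azumaya order $\cA_C\subset E_p$ over the local ring of $C$ with $\cA_C\otimes\cO=\End(\cL)$.
\end{corollary}
\begin{proof}
Scale two optimal lattices so that $\cL\subset\cL'$ and $\cL\not\subset\pi\cL'$. The inclusion induces a nonzero compatible map, so $\cL=\cL'$. The Galois group of $\kappa_p$ over $k_p(C)$ acts on $\End(S)$. It fixes $E_p$ and $k_p$, so it permutes the orders attached to optimal lattices. Hence $\End(\cL)$ is stable. It descends to the completion of $E_p$ along $C$, and we intersect with $E_p$.
\end{proof}

\subsection{Derivations}

The next result is the infinitesimal counterpart of Proposition \ref{proposition:schur}.

\begin{proposition}\label{proposition:tangent}
Let $C$ be exceptional, with optimal lattice $\cL$. Every tangent derivation $\bar\delta:\cA_C\to\End(\cL/\pi\cL)$ vanishes on the center of $\cA_C$. Moreover, there is a finite set of matrices $g$ such that tangency for these already implies the conclusion.
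\end{proposition}
\begin{proof}
Tameness does not depend on $w$, so it suffices to prove that $\bar\delta(w)=0$ and apply this to two independent linear forms $w$ over $\kk$.

Choose a basis of $\cL$, and let $\partial_w,\partial_\pi$ act entrywise on matrices. On the center, $\bar\delta$ equals $\alpha\partial_w+\beta\partial_\pi$ modulo $\pi$, where $\alpha=\bar\delta(w)$ and $\beta=\bar\delta(\pi)$. The difference of these two derivations is inner, because $\cA_C$ is Azumaya. So for some $\gamma\in\End(\cL)$, the derivation
$$
\delta=\pi^{-1}\bigl(\alpha\partial_w+\beta\partial_\pi+[\gamma,-]\bigr):E_p\longrightarrow\End(S)
$$
has the property that $\pi\delta$ reduces to $\bar\delta$. Let $a\in E_p$ act on $S[\eps]$ by $a+\eps\delta(a)$, and consider the subspace $\Lambda^\eps=\Lambda[\eps]$.

Let $g$ be a matrix over $E$ with $N$ columns, and let $z\in\Rel(g)$. By tangency, $\delta(z)$ lies in $\pi^{-1}\Rel(g)\End(\cL)+\End(\cL)^N$. Since $\delta(g)z=-g\delta(z)$, we obtain
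$$
\delta(g)(\ker g\cap\cL^N)\subset g\cL^N .
$$
For every test matrix $h$, say with $N$ columns, this gives an exact sequence
$$
0\to h\Lambda^N\xrightarrow{\ \eps\ }h(\Lambda^\eps)^N\to h\Lambda^N\to0 .
$$
It follows that $\ell_h(\Lambda^\eps)=2\ell_h(\Lambda)$, that $\Lambda^\eps$ is good with all $F_j\Lambda^\eps$ free over $\kappa[\eps]$, and that its differential module $H^\eps$ is an extension of $H$ by $H$.

By \ref{item:LT}, $H$ is defined over $\kk$. Take the operator attached to a basis of $H$ over $\kk((t))$, scaled so that its kernel $\End(H)$ has coordinates in $H_0$. Lemma \ref{lemma:semicont}, applied to $\Lambda\oplus\Lambda$ and $\Lambda^\eps$, gives
$$
\dim\Hom(H,H^\eps)\geq2\dim\End(H).
$$
Hence the extension splits, and $H^\eps\cong H[\eps]$. By Lemma \ref{lemma:tau}\ref{item:local} and \eqref{eq:shift}, $\tau(\Lambda^\eps)$ differs from $\tau(H_0[\eps])\in\kappa$ by an integer. So its coefficient of $\eps$ is zero.

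On the other hand, by Lemma \ref{lemma:tau}\ref{item:residue} and Lemma \ref{lemma:charp}\ref{item:inner}, this coefficient equals
$$
\Res\tr(\delta y\,\partial_\pi x-\delta x\,\partial_\pi y)\,d\pi
=-\Res\langle\delta,\partial_\pi\rangle\,d\pi
=-\alpha\Res\langle\partial_w,\partial_\pi\rangle\frac{d\pi}{\pi}.
$$
By \eqref{eq:form}, $\langle\partial_w,\partial_\pi\rangle$ is a unit of $\cO$. Thus $\alpha=0$.

The argument used only countably many matrices, and they did not depend on $\bar\delta$. The last claim follows from \ref{item:diagonal} in Section \ref{section:ultra}.
\end{proof}

We can now prove the result on which Theorem \ref{theorem:main} depends.

\begin{theorem}\label{theorem:rigid}
After replacing $U$ by $U+\lambda V$ for a suitable $\lambda\in\kk$, there is a rigid maximal order $\cA\subset E_p$ over $k_p(U)[V]$.
\end{theorem}
\begin{proof}
Fix a finite set of matrices that works in Proposition \ref{proposition:tangent} for all exceptional curves. The space $\cL/\pi\cL$ and the subspaces $\Rel(g,\cL)$ for these $g$ are defined over a dense open subset $\widetilde C$ of a finite separable cover of $C$. For two exceptional curves $C,C'$, possibly equal, consider the points of $\widetilde C\times\widetilde C'$ at which the two systems of subspaces are isomorphic. They form a constructible set, and we claim that it is not dense.

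Otherwise there is an isomorphism over the function field of $\widetilde C\times\widetilde C'$, since the conditions on it are linear. Differentiation in the direction of $\widetilde C$ preserves the subspaces coming from $C'$. Transport it to a connection $\nabla$ on the space coming from $C$. Then $a\mapsto[\nabla,a]$ is a derivation of $\cA_C$ that is tangent for our matrices and nonzero on the center. Projecting its coefficients linearly onto $k_p(\widetilde C)$ contradicts Proposition \ref{proposition:tangent}.

So these pairs $(c,c')$ lie on finitely many curves in $C\times C'$. On each such curve other than the diagonal, $U+\lambda V$ takes the same value at $c$ and $c'$ identically for at most one $\lambda\in k_p$. Choose $\lambda$ avoiding these values, and replace $U$ by $U+\lambda V$.

Let $\cA$ be the order over $k_p(U)[V]$ whose localizations are the $\cA_C$, where $C$ runs over the curves on which $U$ is nonconstant. It exists by \eqref{eq:ordinary}, and it is Azumaya and hence maximal. We have
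$$
\dim_{k_p(U)}(\cA+a_i\cA)/\cA=p\sum_C[k_p(C):k_p(U)]\,\operatorname{length}(\cL_C+a_i\cL_C)/\cL_C ,
$$
where $\cL_C$ is optimal. Only exceptional curves contribute, and their terms are bounded since $\cL_C$ is tame. This proves Definition \ref{definition:rigid}\ref{item:bounded}.

Let $\delta:\cA\to B$ be a nonzero tangent derivation, with $B$ as in Definition \ref{definition:rigid}\ref{item:rigid}. Let $\Omega$ be a separable closure of $k_p(U)$. We pass to the sub-bimodule generated by $\delta(\cA)$, extend scalars to $\Omega$ and take a quotient. Thus we may assume that $B$ is a simple bimodule over $\cA\otimes_{k_p(U)}\Omega$.

Suppose first that $\Delta$ is invertible on both sides of $B$. Then $\delta$ extends to $\cA[\Delta^{-1}]$, which is generated by the $a_i$ over its center. Tangency for $g=(a_i,-1)$ gives $\delta(a_i)=0$. So $\delta$ kills the entries of $\rho(A_p[q^{-1}])$, and these include $U$ and $V$. Hence $\delta=0$, a contradiction.

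Otherwise $V$ acts on one side of $B$ through a root of $\Delta$, which lies in $\Omega$ because $\deg\Delta<p$. By the hypothesis on eigenvalues, $V$ also acts on the other side through an element of $\Omega$. Therefore
$$
B=\Hom_\Omega(S_{c'},S_c),
$$
where $c,c'$ are $\Omega$-points of the plane with first coordinate $U$, and $S_c,S_{c'}$ are the corresponding simple modules. Each of $c,c'$ is a generic point of a curve, at least one of these curves is exceptional, and $S_c,S_{c'}$ are the reductions of the optimal lattices.

The derivation $\delta$ is inner. If $c=c'$, this follows from Proposition \ref{proposition:tangent}. If $c\neq c'$, it follows by applying $\delta$ to $aV=Va$. Write $\delta=[\gamma,-]$ with $\gamma\neq0$. Tangency says exactly that $\gamma:S_{c'}\to S_c$ is compatible. By Proposition \ref{proposition:schur}, $\gamma$ is bijective. We claim that $c=c'$.

If both curves are exceptional, this follows from the choice of $\lambda$. Suppose that one of them is ordinary. For that curve the subspaces $\Rel((a_i,-1),\cL)$ are graphs, so the same holds for the other. By Nakayama's lemma the $a_i$ preserve both lattices, and $\gamma$ induces an isomorphism $S_{c'}^r\to S_c^r$ of $A_p$-modules. The element $q$ is invertible on these modules, and $V\in k_p[X,Y,q^{-1}]$. So $V$ has the same value at $c$ and $c'$, as claimed.

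Thus $\gamma$ is a compatible endomorphism. By Proposition \ref{proposition:schur} it is a scalar, and $\delta=0$. This contradiction proves Definition \ref{definition:rigid}\ref{item:rigid}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AD} J.~Alev and F.~Dumas, \emph{Invariants du corps de Weyl sous l'action de groupes finis}, Comm. Algebra \textbf{25} (1997), 1655--1672.

\bibitem{Artin} M.~Artin, \emph{Some problems on three-dimensional graded domains}, Representation theory and algebraic geometry, London Math. Soc. Lecture Note Ser. 238, Cambridge Univ. Press, 1997, 1--19.

\bibitem{Bavula} V.~V. Bavula, \emph{A question of Rentschler and the Dixmier problem}, Ann. of Math. (2) \textbf{154} (2001), 683--702.

\bibitem{Bell} J.~P. Bell, \emph{Division algebras of Gelfand--Kirillov transcendence degree 2}, Israel J. Math. \textbf{171} (2009), 51--60.

\bibitem{BIR} J.~P. Bell, C.~Ingalls and R.~Ramkumar, \emph{Embeddings of quotient division algebras of rings of differential operators}, arXiv:1411.3574.

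\bibitem{BKK} A.~Belov-Kanel and M.~Kontsevich, \emph{The Jacobian conjecture is stably equivalent to the Dixmier conjecture}, Mosc. Math. J. \textbf{7} (2007), 209--218.

\bibitem{Dodd} C.~Dodd, \emph{The $p$-cycle of holonomic D-modules and quantization of exact algebraic Lagrangians}, arXiv:1510.05734.

\bibitem{Fryer} S.~Fryer, \emph{The $q$-division ring and its fixed rings}, arXiv:1310.5071.

\bibitem{Gabriel} P.~Gabriel, \emph{Des cat\'egories ab\'eliennes}, Bull. Soc. Math. France \textbf{90} (1962), 323--448.

\bibitem{GS} P.~Gille and T.~Szamuely, \emph{Central simple algebras and Galois cohomology}, Cambridge Univ. Press, 2006.

\bibitem{GZ} K.~Goodearl and J.~J. Zhang, \emph{Poisson fields of two variables}, arXiv:2605.24835.

\bibitem{Langton} S.~G. Langton, \emph{Valuative criteria for families of vector bundles on algebraic varieties}, Ann. of Math. (2) \textbf{101} (1975), 88--110.

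\bibitem{LT} N.~Lauritzen and J.~F. Thomsen, \emph{Finitely generated bimodules over Weyl algebras}, arXiv preprint, 2023.

\bibitem{Malgrange} B.~Malgrange, \emph{Sur les points singuliers des \'equations diff\'erentielles}, Enseign. Math. (2) \textbf{20} (1974), 147--176.

\bibitem{Miyanishi} M.~Miyanishi, \emph{Open algebraic surfaces}, CRM Monograph Series 12, Amer. Math. Soc., 2001.

\bibitem{vdPS} M.~van der Put and M.~F. Singer, \emph{Galois theory of linear differential equations}, Springer, 2003.

\bibitem{Revoy} P.~Revoy, \emph{Alg\`ebres de Weyl en caract\'eristique $p$}, C. R. Acad. Sci. Paris S\'er. A \textbf{276} (1973), 225--228.

\bibitem{Russell} P.~Russell, \emph{On affine-ruled rational surfaces}, Math. Ann. \textbf{255} (1981), 287--302.

\bibitem{SVdB} J.~T. Stafford and M.~Van den Bergh, \emph{Noncommutative curves and noncommutative surfaces}, Bull. Amer. Math. Soc. \textbf{38} (2001), 171--216.

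\bibitem{Tate} J.~Tate, \emph{Residues of differentials on curves}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{1} (1968), 149--159.

\bibitem{Tsuchimoto} Y.~Tsuchimoto, \emph{Endomorphisms of Weyl algebra and $p$-curvatures}, Osaka J. Math. \textbf{42} (2005), 435--452.

\end{thebibliography}

\end{document}
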